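\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsthm,amsmath,amssymb,enumerate,fullpage}

\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem*{thm}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{thm1}{Theorem}[section]
\newtheorem{lemma}[thm1]{Lemma}
\newtheorem{proposition}[thm1]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm1]{Remark}
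\newtheorem{notation}[thm1]{Notation}

\begin{document}
\begin{frontmatter}
\title{One-parameter families and stable tubes of tame self-injective algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To each one-parameter family of a tame self-injective algebra we attach a projective line with weights $r_p\in\{1,2,\dots,\infty\}$, which record the ranks of the stable tubes. We show that all but finitely many families satisfy $\sum_p(1-1/r_p)=2$. If the algebra is connected and one family has only finite weights, we show that every indecomposable object of the stable category comes from the derived category of a weighted projective line.

As a consequence, over any connected tame self-injective algebra of non-polynomial growth, all but finitely many families have one of the two shapes known from string and clannish algebras, and all but finitely many stable tubes have rank $1$ or $2$. The results hold in every characteristic.
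\end{abstract}
\end{frontmatter}

\section{Introduction}

Let $k$ be an algebraically closed field. Crawley-Boevey proved in \cite{CB88,CB91} that almost all indecomposable modules of a given dimension over a tame algebra lie in families of homogeneous tubes, each indexed by a cofinite subset of $\PP^1$. His theorem does not say what happens at the missing points. For tame hereditary and tubular algebras they are filled by tubes of higher rank, and one obtains a weighted projective line \cite{Ri84,GL87}. For string algebras a typical band gives a family indexed by $\PP^1$ minus two points \cite{BR87}. For clannish algebras there is a second kind of band, indexed by $\PP^1$ minus one point and having two tubes of rank $2$ \cite{CB89}.

Valdivieso-D\'iaz showed in \cite{VD} that the Jacobian algebras of closed surfaces, apart from spheres with few punctures, have exponential growth, and that their stable Auslander-Reiten quivers consist of tubes of rank $1$ or $2$. These algebras were missing from the list of tame symmetric algebras with periodic modules announced in \cite[Theorem 6.2]{ES08}. Ladkani \cite{Lad16} and Erdmann and Skowro\'nski \cite{ES18} then found larger classes with the same tubes. Outside the periodic case, Brauer graph algebras have finitely many tubes of higher rank \cite{Duf18}. Each of these results depends on a particular construction of the algebra. We show that the pattern is forced by tameness.

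Let $\cM$ be a family of a tame self-injective algebra $A$, and let $p\in\PP^1$ have local parameter $t$. A stable tube of rank $r$ is \emph{attached} to $(\cM,p)$ if, up to projective summands, its modules are the quotients of a chain of lattices $\Lambda_a\supset\Lambda_{a+1}$, with $\Lambda_{a+r}=t\Lambda_a$, in the completion at $p$ of the generic fibre of $\cM$ (see Lemma \ref{chain}). We prove in Proposition \ref{attached} that every stable tube is attached to exactly one pair, and that each pair carries at most one tube. The \emph{weight} $r_p$ is the rank of that tube. If there is no tube, we put $r_p=\infty$ and call $p$ a \emph{puncture}. The \emph{type} of $\cM$ is the list of its weights different from $1$.

\begin{thm}
Let $A$ be a connected tame self-injective algebra of infinite representation type.
\begin{enumerate}[(a)]
\item All but finitely many families satisfy $\sum_p(1-1/r_p)=2$, that is, they have one of the types
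$$(\infty,\infty),\quad(2,2,\infty),\quad(2,2,2,2),\quad(3,3,3),\quad(2,4,4),\quad(2,3,6).$$
There is no exception if the simple modules are $\Omega$-periodic.
\item Suppose that some family has no puncture, and let $\XX$ be the weighted projective line with its weights. Then there is a triangle functor $F\colon D^b(\coh\XX)\to\underline{\operatorname{mod}}\,A$ such that every indecomposable object is isomorphic to the image of an indecomposable object. Moreover, $A$ is of polynomial growth.
\item If $A$ is not of polynomial growth, then every family has a puncture, all but finitely many families have type $(\infty,\infty)$ or $(2,2,\infty)$, and all but finitely many stable tubes have rank $1$ or $2$.
\end{enumerate}
\end{thm}

Part (b) agrees with the description of self-injective algebras of polynomial growth in \cite{Sk06,BES15}, which we do not use. Part (a) is analogous to the theorem of Drozd and Greuel \cite{DG01} that a projective curve with a tame category of vector bundles is elliptic or a cycle of projective lines. The finiteness in (a) uses the recent theorem of Chen, Chen, Wen and Xia \cite{CCWX} that tame algebras have representation dimension at most $3$.

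Erdmann and Skowro\'nski asked in \cite[Section 1]{ES18} whether a connected tame symmetric algebra of non-polynomial growth with periodic simple modules is periodic of period $4$. This question motivates the study of algebras of generalized quaternion type in \cite{ES19,EHS23}. As a special case of the Theorem we obtain the answer at the level of modules.

\begin{corollary}
Let $A$ be a connected tame self-injective algebra, not of polynomial growth.
\begin{enumerate}[(i)]
\item If the simple modules are $\Omega$-periodic, then every component of the stable Auslander-Reiten quiver is a tube of rank $1$ or $2$. If moreover $A$ is symmetric, every simple module has period exactly $4$.
\item If $A=\End_\cC(T)$ for a cluster-tilting object $T$ in a Hom-finite $2$-Calabi-Yau triangulated category $\cC$, then $A$ is weakly symmetric, and $\Sigma^2X\cong X$ for every $X\in\cC$.
\end{enumerate}
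\end{corollary}

\begin{notation}
From now on $A$ is basic, connected, tame and self-injective. We write $\cT$ for its stable category, $\Sigma=\Omega^{-1}$ for the suspension, $\nu$ for the Nakayama functor and $\tau=\Omega^2\nu$. The groups $\Hom$ and $\Ext^i=\Hom(-,\Sigma^i-)$ are taken in stable categories, and $\Hom_A$ denotes ordinary homomorphisms. We omit $\Sigma$ on morphisms and ignore the resulting signs. A module is \emph{periodic} if it is $\tau$-periodic in $\cT$. An \emph{AR class} is the connecting map of an Auslander-Reiten triangle. We use the Harada-Sai lemma: a composite of $2^d$ radical maps between indecomposable modules of dimension at most $d$ is zero.
\end{notation}

\section{Proof of the results}

We show first that every stable tube is attached to a point of a family. We then compute the weights, and finally we treat families without punctures.

Let $B$ be a commutative noetherian $k$-algebra. A \emph{$B$-lattice} is an $A\otimes B$-module which is finitely generated and projective over $B$, for example $Y_B=Y\otimes B$ for an $A$-module $Y$. The lattices form a Frobenius category, with stable category $\cT_B$. Let $P_\bullet$ be a complete projective resolution of the bimodule $A$. The groups $\Ext^i(L,L')$ are the cohomology of the complex $\Hom_{A\otimes B}(P_\bullet\otimes_AL,L')$ of finitely generated projective $B$-modules, and this complex commutes with base change.

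The functor $\tau=\Omega^2_{A^e}(DA)\otimes_A-$ acts on $\cT_B$. The Auslander-Reiten formula holds for these complexes: the $B$-dual of the complex of $(L,L')$ is homotopy equivalent to the complex of $(L',\Sigma\tau L)$. The pairing is given by traces $\tr\colon\Ext^1(L,\tau L)\to B$, which commute with base change and satisfy $\tr(\tau f\circ g)=\tr(g\circ f)$.

\begin{thm1}[{\cite{CB88,CB91}}]\label{CB}
There is a set of lattices $\cM$, each free over a localization $k[x]_f$, with the following properties.
\begin{enumerate}[(i)]
\item On finite dimensional modules, $\cM\otimes_{k[x]_f}-$ preserves indecomposability, non-isomorphism and Auslander-Reiten sequences.
\item For each $d$, only finitely many $\cM$ have rank at most $d$, and all but finitely many indecomposable modules of dimension $d$ have the form $M_\lambda^{(n)}=\cM/(x-\lambda)^n\cM$.
\end{enumerate}
\end{thm1}

These lattices are the \emph{families}, and the modules $M_\lambda=M_\lambda^{(1)}$ are their \emph{members}. By Chevalley's theorem, two families share either finitely many or almost all members. We discard repetitions, so that the first alternative holds. The algebra is of polynomial growth if the number of families of rank at most $d$ is bounded by a polynomial in $d$. By (ii), a module whose $\tau$-orbit has bounded dimension is periodic.

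In each dimension these statements are of first order, so they persist over every algebraically closed extension $\bar k$ of $k$. Thus an indecomposable $A\otimes\bar k$-module is either defined over $k$, or isomorphic to $M_\xi^{(n)}$ for a unique family, a unique $\xi\in\bar k\setminus k$ and a unique $n$.

If $L$ is a lattice over $k(x)$, $k[[t]]$ or $k((t))$, differentiating the matrices of the action gives a class $\partial L\in\Ext^1(L,L)$, natural in $L$. For $h\colon L\to\tau L$ we put $\Tr(h)=\tr(h\circ\partial L)$.

Let $M=M_x=\cM\otimes k(x)$. Over the algebraic closure of $k(x)$, the module $M$ is indecomposable and $\tau$-invariant, and $\partial M$ is its AR class. Hence there is an isomorphism $\varphi_x\colon\tau M\to M$ over $k(x)$ with $\Tr(\varphi_x^{-1})=1$. Moreover, $\chi(h)=\Tr(\varphi_x^{-1}h)$ defines an algebra homomorphism $\chi\colon\End(M)\to k(x)$ with nilpotent kernel.

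We say that $\cM$ \emph{crosses} $Y$ if $\Ext^i(M,Y_{k(x)})\neq0$ for some $i$. We filter $H(x)=\Ext^1(M_x,Y_{k(x)})$ as follows. Let $x'$ be a second variable, put $H_0=0$, and put
$$H_i(x)=\{\xi\in H(x)\mid \xi\circ\Hom_{k(x,x')}(M_{x'},M_x)\subset H_{i-1}(x')\otimes k(x,x')\}.$$

\begin{lemma}\label{layers}
We have $H_i=H$ for large $i$. In particular, $H_1\ne0$ if $H\neq0$.
\end{lemma}

\begin{proof}
Let $\xi\notin H_i$. Using a new variable at each step, we find maps $g_j\colon M_{x_j}\to M_{x_{j-1}}$ with $\xi g_1\cdots g_i\neq0$. Over the algebraic closure of $k(x_0,\dots,x_i)$, the $M_{x_j}$ are non-isomorphic indecomposable modules of the same dimension. So $i$ is bounded by the Harada-Sai lemma.
\end{proof}

Now let $O=k[[t]]$ and $K=k((t))$, with valuation $v$. For an $O$-lattice $L$ and an $A$-module $Y$, put
$$\fa_L(Y)=\tors\Ext^1(L,Y_O),\qquad \fb_L(Y)=\tors\Ext^1(Y_O,L).$$
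The Auslander-Reiten formula gives a natural perfect pairing $\fa_L(Y)\times\fb_{\tau L}(Y)\to K/O$. If $f$ is the Bockstein of $\bar f\colon L/t^nL\to Y\otimes O/t^n$, then $\langle f,g\rangle=t^{-n}\tr(g\bar f)$.

The category $\cT_O$ is the singularity category of $A\otimes O$, so it contains the modules $N$ of finite length. For these, local duality over $O$ and extension of scalars give
\begin{equation}\label{adj}
\Hom_{\cT_O}(N,\Sigma Y_O)=\Hom_\cT(N,Y),\qquad\Hom_{\cT_O}(Y_O,N)=\Hom_\cT(Y,N).
\end{equation}
On the left, the identity of $N$ corresponds to the extension $0\to N[[s]]\xrightarrow{s-t}N[[s]]\to N\to0$, where $s$ is the variable of the second factor of $N\otimes O$.

Let $u\colon\Lambda'\to\Lambda$ be a morphism of $\cT_O$ which is invertible over $K$. After adding projective lattices it is represented by an inclusion, so its cone $N=N(u)$ is a module of finite length. The maps $\Lambda\to N\to\Sigma\Lambda'$ and \eqref{adj} give canonical elements $\iota\in\fa_\Lambda(N)$ and $\kappa\in\fb_{\Lambda'}(N)$ with the following property.
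\begin{enumerate}
\item[(U)] Every $f\in\fa_\Lambda(Y)$ with $u^*f=0$ equals $\theta_*\iota$ for some $\theta\colon N\to Y$. Every $g\in\fb_{\Lambda'}(Y)$ with $u_*g=0$ equals $\theta^*\kappa$ for some $\theta\colon Y\to N$.
\end{enumerate}
We write $N_n(\Lambda)=\Lambda/t^n\Lambda$ for the cone of $t^n\colon\Lambda\to\Lambda$.

\begin{lemma}\label{residue}
For $h\colon L\to\Lambda$ and $h'\colon\Lambda'\to\tau L$ we have $\langle h^*\iota,h'_*\kappa\rangle=\Tr(\tau h\circ h'\circ u^{-1})$ in $K/O$.
\end{lemma}

\begin{proof}
By naturality we may assume that $h$ is the identity. For large $n$ the map $t^n$ factors through $u$, and naturality for the resulting map $N_n(\Lambda)\to N$ reduces us to $u=t^n$.

Write $\Lambda=k^d\otimes O$, and let $a\in A$ act by $a(t)=\sum a_jt^j$. For $y\in k^d$ and $i<n$, the class $\kappa$ is represented by the cocycle $(a,t^iy)\mapsto\sum_{j\ge n-i}a_jt^{i+j-n}y$. The class $\iota$ is the Bockstein of $y\mapsto\sum_{i<n}t^iy\otimes t^{n-1-i}$. Their composite is the cocycle
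$$a\longmapsto\sum_j\min(j,n)\,a_jt^{j-1}\equiv a'(t)\pmod{t^n},$$
which represents $\partial\Lambda$. So the pairing is $t^{-n}\Tr(h')$.
\end{proof}

The next lemma adapts to stable tubes the usual construction of adic and Pr\"ufer modules (see \cite{Kr98}).

\begin{lemma}\label{chain}
Consider a stable tube of rank $r$.
\begin{enumerate}[(i)]
\item It has a \emph{chain}: there are $O$-lattices $\Lambda_a\supset\Lambda_{a+1}$, for $a\in\mathbb Z$, with $\Lambda_{a+r}=t\Lambda_a$, such that the $X_{a,b}=\Lambda_a/\Lambda_b$, for $a<b$ modulo $(r,r)$, are the objects of the tube in $\cT$, and the sequences
\begin{equation}\label{mesh}
0\to X_{a+1,b+1}\to X_{a+1,b}\oplus X_{a,b+1}\to X_{a,b}\to0
\end{equation}
induce its Auslander-Reiten triangles.
\item For any chain, $\fa_{\Lambda_i}(Y)=0$ if $Y$ is indecomposable and not in the tube. The module $\fa_{\Lambda_i}(X_{a,b})$ is cyclic, and its length is the number of $j\in[a,b)$ with $j\equiv i\pmod r$. It is generated by the restriction of $\iota$ to $\Lambda_j\cong\Lambda_i$, for the least such $j\geq a$.
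\end{enumerate}
\end{lemma}

\begin{proof}
(i) By induction on $b-a$ we construct modules $X_{a,b}$, injections $\mu\colon X_{a+1,b}\to X_{a,b}$ and surjections $\pi\colon X_{a,b+1}\to X_{a,b}$, periodic in $(a,b)$, such that \eqref{mesh} is as required. We start with $X_{a,a}=0$, the modules at the mouth, and the almost split sequences ending there.

Suppose that the triangle ending in $X_{a,b}$, and those below it, have been constructed. Then every radical map $\theta\colon W\to X_{a,b}$, with $W$ in the tube and of quasi-length at least $b-a$, factors through $\pi$ in $\cT$. Indeed, $\theta=\pi\theta_1+\mu\theta_2$, the map $\theta_2$ factors through $\pi$ by induction, and $\mu\pi=\pi\mu$.

For the inductive step we are given irreducible maps $\pi\colon X_{a+1,b+1}\to X_{a+1,b}$ and $\mu\colon X_{a+1,b}\to X_{a,b}$. Choose an Auslander-Reiten triangle ending in $X_{a,b}$ with $\mu$ as a component. By the previous paragraph, its component $X_{a+1,b+1}\to X_{a+1,b}$ is $\pi$ composed with an automorphism, so we may assume that it is $\pi$. The triangle is then a homotopy cartesian square. Hence its connecting map is the image of a class $\varepsilon\in\Ext^1(X_{a,b},\ker\pi)$ such that $\mu^*\varepsilon$ is the class of $\pi$. Let $X_{a,b+1}$ be the extension given by $\varepsilon$. The pullback square along $\mu$ gives \eqref{mesh}.

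Finally, put $\Lambda_a=\varprojlim_bX_{a,b}$, with inclusions induced by $\mu$, and let $t$ act by $\mu^r$.

(ii) The spaces $\fa_{\Lambda_i}(Y)$ form a nilpotent representation of the cyclic quiver with $r$ vertices. By (U), $\theta\mapsto\theta_*\iota$ maps $\Hom(X_{a,b},Y)$ onto the kernel of $\fa_{\Lambda_a}(Y)\to\fa_{\Lambda_b}(Y)$. The maps $\theta$ with $\theta_*\iota=0$ come from $\Hom(\Lambda_b,Y_O)$, so they extend to $X_{a-1,b}$. Therefore the multiplicity of the uniserial representation supported on $[a,b)$ is the dimension of the cokernel of
$$\Hom(X_{a,b-1}\oplus X_{a-1,b},Y)\to\Hom(X_{a,b},Y).$$
This is the multiplicity of $X_{a,b}$ in $Y$, and for $Y=X_{a,b}$ the identity gives the generator $\iota$.
\end{proof}

Applying (ii) to the homogeneous tubes of a family, over $\bar k$, we obtain for every $A\otimes\bar k$-module $Y$
\begin{equation}\label{torsion}
\tors\Ext^1(\cM\otimes\bar k,\,Y\otimes k[x]_f)\cong\bigoplus\bar k[x]/(x-\xi)^n,
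\end{equation}
where the sum runs over the summands $M_\xi^{(n)}$ of $Y$.

To compute $\fa_L(N(u))$ in general we use two variables. Let $L$ be a lattice over $k[[s]]$ and $\Lambda$ a lattice over $k[[t]]$. Put $S=k[[s,t]]$ and $Q^i(\Lambda)=\Ext^i(L\otimes S,\Lambda\otimes S)$. Let $\Theta(\Lambda)=(st)^c\tors Q^1(\Lambda)$, with $c$ so large that no associated prime contains $st$. This module is finite and free over $k[[s]]$ and over $k[[t]]$. Its rank $d(L,\Lambda)$ over $k[[s]]$ depends only on the generic fibres of $L$ and $\Lambda$.

\begin{lemma}\label{twovar}
Let $\Lambda,\Lambda'$ be direct sums of lattices from a fixed finite list. There is a constant $c$, depending only on $L$ and on the list, with the following property. If $u\colon\Lambda'\to\Lambda$ is invertible over $K$ and divisible by $t^c$, then the natural map
$$\Theta(\Lambda)/u\Theta(\Lambda')\longrightarrow\fa_L(N(u))$$
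has kernel and cokernel killed by $s^c$.

In particular, $\fa_L(N(u))$ is the sum of a module of bounded exponent and of $d(L,\Lambda)$ cyclic modules, whose lengths tend to infinity with the power of $t$ dividing $u$.
\end{lemma}

\begin{proof}
We say that something holds \emph{up to $s$} if it holds after multiplication by a power of $s$ depending only on $L$ and the list. With $N=N(u)$ there is an exact sequence
$$Q^1(\Lambda')\xrightarrow{u}Q^1(\Lambda)\to\Ext^1(L,N[[s]])\to Q^2(\Lambda')\xrightarrow{u}Q^2(\Lambda).$$
The map $u$ is bijective after inverting $t$. For large $c$ it kills the $t$-power torsion of $Q^1(\Lambda')$. We use two facts about each fixed $Q^i$. Its submodules of finite length vanish up to $s$. Also, up to $s$, every torsion element of $Q^1$ is the sum of an element of $\Theta$ and a $t$-power torsion element.

If $uy\in\Theta(\Lambda)$, then $y$ is torsion, so $uy\in u\Theta(\Lambda')$ up to $s$. This bounds the kernel.

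Let $f\in\fa_L(N)$. Its image in $Q^2(\Lambda')$ is killed by powers of $s$ and of $t$. So, up to $s$, $f$ is the image of some $y\in Q^1(\Lambda)$, and $s^ay\in uQ^1(\Lambda')$ for some $a$. The double duals $Q^1(\Lambda')^{**}$ and $Q^1(\Lambda)^{**}$ are free over $S$. The cokernel of $u$ between them has projective dimension at most $1$ and is killed by a power of $t$, so it has no $s$-torsion. The cokernel of $Q^1(\Lambda')\to Q^1(\Lambda')^{**}$ has finite length. Hence, up to $s$, we may assume that $y$ is torsion, and then that $y=y_0+y_1$ with $y_0\in\Theta(\Lambda)$ and $y_1$ killed by a power of $t$.

The image of $y_1$ is $s$-torsion, so $s^ay_1=uy'$ for some $a$ and $y'$. Here $y'$ is $t$-power torsion, so $uy'=0$. Thus $y_1$ generates a module of finite length, and it vanishes up to $s$. This bounds the cokernel.

The last assertion follows because $t$ acts topologically nilpotently on the free $k[[s]]$-module $\Theta(\Lambda)$.
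\end{proof}

For $p\in\PP^1$, let $O_p$ be the completed local ring, with parameter $x-p$ or $1/x$ and fraction field $K_p$. A \emph{lattice at $(\cM,p)$} is an $O_p$-lattice whose generic fibre is stably isomorphic to $M\otimes K_p$.

Let $L$ be such a lattice, call its parameter $s=s(x)$, and let $\Lambda$ be any $k[[t]]$-lattice. The module $Q^1(\Lambda)[1/st]$ is a flat base change of $\Ext^1(\cM\otimes K,\Lambda_K\otimes k[x]_f)$. By \eqref{torsion}, the operator $s$ on $\Theta(\Lambda)\otimes\bar K$ has one Jordan block, of size $n$ and eigenvalue $s(\xi)$, for each summand $M_\xi^{(n)}$ of $\Lambda\otimes\bar K$ with $0<v(s(\xi))<\infty$.

The rank of $\Theta(\Lambda)$ over $k[[s]]$ is the valuation of the determinant of $s$. Its rank over $k[[t]]$ is $d(\Lambda,\tau L)=d(\Lambda,L)$, by the Auslander-Reiten formula at the primes of height one of $S$. Summing over the same summands, we get
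\begin{equation}\label{ranks}
d(L,\Lambda)=\sum n\,v(s(\xi)),\qquad d(\Lambda,L)=\sum n.
\end{equation}
In particular, if $\Lambda$ is a lattice at $(\cM',p')$, then $d(L,\Lambda)$ is $1$ for $(\cM',p')=(\cM,p)$ and $0$ otherwise.

\begin{proposition}\label{attached}
For each stable tube there is exactly one pair $(\cM,p)$ such that, after a change of parameter, its chains consist of lattices at $(\cM,p)$. It is the only pair for which $\fa_L$, with $L$ at $(\cM,p)$, has unbounded exponent on the tube. At most one tube is attached to each pair.
\end{proposition}

\begin{proof}
Take a chain and put $\Lambda=\Lambda_0$. Since $\fa_\Lambda$ has unbounded exponent, $\Lambda_K$ is not projective.

Suppose that $\Lambda\otimes\bar K$ has a non-projective indecomposable summand $W\otimes\bar K$ defined over $k$, and let $\delta$ be the AR class ending in $W$. Then there is $h\colon\Lambda\to W_O$ such that $\delta h$ is not torsion. Reducing modulo $t^n$, we see that $W$ is a summand of $X_{0,nr}$ for all large $n$. This is absurd.

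Hence there is a summand $M_\xi^{(n)}$ with $\xi\notin k$. Let $p$ be the centre of $\xi$ in $\PP^1$, and let $L$ be a lattice at $(\cM,p)$. By Lemmas \ref{twovar} and \ref{chain}, $N_n(L)$ has $d(\Lambda,L)$ summands in the tube whose quasi-lengths tend to infinity with $n$. For a lattice $L_1$ at any pair, each of them contributes $d(L_1,\Lambda)$ summands of unbounded length to $\fa_{L_1}(N_n(L))$. Thus
$$d(\Lambda,L)\,d(L_1,\Lambda)\le d(L_1,L).$$
Taking $L_1=L$ gives $d(\Lambda,L)=d(L,\Lambda)=1$. Taking $L_1$ at another pair gives $d(L_1,\Lambda)=0$.

By \eqref{ranks}, $\Lambda\otimes\bar K$ has only one non-projective summand $M_\xi$, and $s(\xi)$ is a parameter of $K$. So $\Lambda$ is a lattice at $(\cM,p)$. The second assertion follows from Lemma \ref{twovar}. Two tubes attached to $(\cM,p)$ would give two summands of unbounded length in $\fa_L(N_n(L))$, whereas $d(L,L)=1$.
\end{proof}

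Now we turn to the weights. Fix $(\cM,p)$, write $O=O_p$ and $K=K_p$, with parameter $t$, and write $M$ for $M\otimes K$. A \emph{marked lattice} is a lattice $L$ with a stable isomorphism $L_K\cong M$. A morphism $h$ of marked lattices has a \emph{character} $\chi(h)\in K$. For direct sums of marked lattices, $\chi(h)$ is a matrix.

We write $tL$ for $L$ with its marking multiplied by $t$. We mark $\tau L$ by means of
\begin{equation}\label{phi}
\varphi=(t\,dx/dt)\,\varphi_x\colon\tau M\to M.
\end{equation}
Then $\Tr(h)=t^{-1}\chi(h)$ for $h\colon L\to\tau L$, where $\Tr$ is formed with $d/dt$.

Below, $c$ denotes constants which depend only on the finitely many isomorphism classes of marked lattices under consideration, and $n$ is large compared with $c$. Let $\Lambda,\Lambda'$ be sums of $m$ marked lattices, let $u\colon\Lambda'\to\Lambda$ be invertible over $K$ and divisible by $t^{n-c}$, and put $N=N(u)$. For a marked lattice $L$ we have:
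\begin{enumerate}
\item[(C1)] If $h\colon L\to\Lambda$ is divisible by $t^c$, then $h^*\colon\fa_\Lambda(Y)\to\fa_L(Y)$ depends only on $\chi(h)$.
\item[(C2)] Every element of $t^c\fa_L(N)$ has the form $h^*\iota$ with $h\colon L\to\Lambda$. If $m=1$, then $t^c\fa_L(N)$ is cyclic.
\item[(C3)] $\langle h^*\iota,h'_*\kappa\rangle=t^{-1}\chi(h')\chi(u)^{-1}\chi(h)$ in $K/O$.
\end{enumerate}
Indeed, $\Theta(\Lambda)$ is free of rank $m$ over $S/(s-t)$. The Bockstein $\beta\colon\Hom(L,\Lambda)\to Q^1(\Lambda)$ of $s-t$ has as image the annihilator of $s-t$, and $\beta(h)$ maps to $h^*\iota$. So (C2) follows from Lemma \ref{twovar}.

Over $K$, and for $m=1$, $\beta$ is an $\End(M)$-linear map onto a line, so it is proportional to $\chi$. Hence, if $\chi(h)=0$, then $\beta(h)$ generates a module of finite length and $t^ch^*\iota=0$. Together with (U), this gives (C1). Finally, (C3) is Lemma \ref{residue}. The duals of (C1) and (C2), for $\fb$ and $\kappa$, follow by passing to $A^{\rm op}$.

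For $f\in\fa_L(N)$, write $t^cf=h^*\iota$ and put $\chi(f)=t^{-c}\chi(h)\in K^m$. By (C3) this is well defined modulo $t^{n/2}$, and we write $\equiv$ for congruence modulo $t^{n/2}$. Dually, we define $\chi(g)$ for $g\in\fb_L(N)$.

A map $\theta\colon N(u)\to N(u_1)$ in $\cT$, between two such modules, has two characters
$$\chi(\theta)=\chi(\theta_*\iota),\qquad\chi'(\theta)=\chi(\theta^*\kappa).$$
By (C2) we have $\chi(\theta_*f)\equiv\chi(\theta)\chi(f)$, so $\chi$ is multiplicative, and dually so is $\chi'$. If $\chi(u)=t^nX$ and $\chi(u_1)=t^{n-a}X_1$, with $X,X_1\in\GL_m(k)$ and $|a|\le c$, then (C3) and the naturality of the pairing give
\begin{equation}\label{topbottom}
\chi(\theta)X\equiv t^{-a}X_1\chi'(\theta).
\end{equation}

For marked lattices $L,L'$, consider the least valuation of $\chi(f)$ for $f\in\fa_L(N_n(L'))$. It is bounded, and it does not decrease with $n$, because of the projections $N_{n+1}\to N_n$. Let $e(L,L')$ be its eventual value. Dually, let $e'(L,L')$ be the eventual least valuation of $\chi(g)$ for $g\in\fb_{L'}(N_n(L))$. Clearly
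$$e(L,tL')=e(t^{-1}L,L')=e(L,L')+1,\qquad e(\tau L,\tau L')=e(L,L').$$

\begin{lemma}\label{order}
The following statements hold, and so do their analogues for $e'$ and $\chi'$.
\begin{enumerate}[(i)]
\item For $\theta\colon N(u)\to N(u_1)$, the entry of $\chi(\theta)$ from a summand $L$ to a summand $L'$ has valuation at least $e(L,L')$.
\item $e(L,L'')\le e(L,L')+e(L',L'')$, and $e(L,L)=0$.
\item $e(L,L')+e(L',\tau L)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), compose $\theta$ with the projection of $N(u_1)$ onto $N_{n-c}(L')$. For (ii), an element realizing $e(L',L'')$ equals $\theta_*\iota$ for some $\theta\colon N_{n'}(L')\to N_n(L'')$, with $n'$ large. Apply $\theta_*$ to an element realizing $e(L,L')$. The inequality gives $e(L,L)\ge0$, and $\iota$ gives equality.

By scaling, (iii) says that $e(L,L')\ge1$ if and only if $e(L',\tau L)\le0$. We show first that $e(L,\tau L)\geq1$. In $N_n(\tau L)$ we have $t^n\kappa=0$. So for $f\in\fa_L(N_n(\tau L))$, (C3) gives $0=\langle t^cf,t^{n-c}\kappa\rangle=t^{-1}\chi(f)$ in $K/O$, as required. By (ii), the sum in (iii) is therefore at least $1$.

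Conversely, suppose that $e(L,L')\ge1$. Choose $h'\colon L'\to\tau L$ of character $t^a$, and put $g=h'_*\kappa\in\fb_{\tau L}(N_n(L'))$. For every $f\in\fa_L(N_n(L'))$ we have $\langle f,t^{n-a}g\rangle=t^{-1}\chi(f)=0$. Hence $t^{n-a}g=0$. By (U), $g=\theta^*\kappa$ for some $\theta\colon N_n(L')\to N_{n-a}(\tau L)$. Then $\chi'(\theta)\equiv t^a$, so $\chi(\theta)\equiv1$ by \eqref{topbottom}. Thus $e(L',\tau L)\le0$. The arguments for $e'$ are dual.
\end{proof}

The next lemma is the source of the number $2$ in the Theorem.

\begin{lemma}\label{rotation}
Suppose that $\cM$ crosses a periodic module. Then there are rational numbers $\rho_p$, almost all equal to $1$, with
$$\sum_{p\in\PP^1}(1-\rho_p)=2,$$
such that for each marked lattice $L$ at $(\cM,p)$ there is a constant $c_0$ with
$$e(L,\tau^jL)\ge\rho_pj-c_0,\qquad e'(L,\tau^jL)\ge\rho_pj-c_0\qquad\text{for all }j\in\mathbb Z.$$
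\end{lemma}

\begin{proof}
Shifting the periodic module and summing over its orbit, we find $Y$, with a fixed isomorphism $\tau Y\cong Y$, such that $H=\Ext^1(M_x,Y_{k(x)})$ has dimension $w>0$. The functor $\tau$ and $\varphi_x$ induce an automorphism $\sigma$ of $H$.

For a marked lattice $L$, let $\Gamma_L\subset H\otimes K$ be the image of $\Ext^1(L,Y_O)$. Let $\vol(L)$ be its index over a fixed $O$-lattice, so that $\vol(tL)=\vol(L)+w$. By \eqref{phi} we have $\Gamma_{\tau L}=(t\,dx/dt)^{-1}\sigma\Gamma_L$. So $\vol(\tau L)=\vol(L)+w\rho_p$, where
$$\rho_p=1+v_p(dx)-v_p(\det\sigma)/w.$$
The sum formula follows, since $dx$ has degree $-2$ and $\det\sigma$ is a rational function.

\smallskip
\emph{Claim. There is a constant $c_1$, depending only on $L$, with the following property. If $\theta\colon Z\to N=N_n(L)$ and $t^{n-\ell}\iota\in\theta_*\fa_L(Z)$, with $0\le\ell\le n$, then $\dim\Ext^1(Z,Y)\ge w(\ell-c_1)$.}

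\smallskip
Identify $\Gamma=\Gamma_L$ with a complement of the torsion in $\Ext^1(L,Y_O)$, and write $H_i$ for $H_i\otimes K$. By \eqref{adj}, an element $\xi\in\Gamma$ gives a class $\xi_N\in\Ext^1(N,Y)$, namely the composite $N\to\Sigma L\to\Sigma^2Y_O$. Let $Y\to E\to N$ be its triangle, and consider the exact sequence
$$\Hom(L,N_O)\xrightarrow{\xi_N}\Ext^1(L,Y_O)\to\Ext^1(L,E_O)\to\Ext^1(L,N_O).$$
Comparing the triangle of $E_O$ with $L\xrightarrow{t^n}L\to N$, we get a lift $\tilde\iota$ of $\iota$ such that $t^n\tilde\iota$ is the image of $\xi$.

Choose $c_1$ so that $t^{c_1}$ kills the $t$-power torsion of $Q^1(L)$, and let $\xi=t^{c_1}\xi_0$ with $\xi_0\in\Gamma\cap H_i$. For $g\in\Hom(L,N_O)$, the composite of $g$ with multiplication by $t^{c_1}$ on $N$ lifts to some $\tilde g\in Q^0(L)$. Then $\xi_Ng$ is the coefficient of $t^{n-1}$ in $\xi_0\tilde g$. So, modulo torsion, the first map in the sequence has image in $H_{i-1}$.

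Suppose now that $\theta^*\xi_N=0$. Then $\theta$ lifts to $E$, so $t^{n-\ell}\iota$ lifts to a torsion element of $\Ext^1(L,E_O)$. This lift differs from $t^{n-\ell}\tilde\iota$ by the image of some $\eta\in\Ext^1(L,Y_O)$. Hence the image of $\xi-t^\ell\eta$ is torsion, and $\xi\in t^\ell\Gamma+H_{i-1}$. This holds for every $i$. By Lemma \ref{layers}, the $k$-linear map $\xi\mapsto\theta^*\xi_N$ on $t^{c_1}\Gamma$ has rank at least $w(\ell-c_1)$. The claim follows.

\smallskip
Let $L'=\tau^jL$ and $e=e(L,L')$. For large $a$ and $n$ there are maps $t^nL\to L'\to t^{-a}L$ which induce the identity of $M$ and whose composite is the inclusion. Let $Z$ be the cone of the first one, and let $\theta\colon Z\to t^{-a}L/t^nL=N_{n+a}(L)$ be the induced map.

If $n$ is large compared with $j$ and $a$, then $\fa_L(Z)$ has an element $f$ whose character has valuation $e$. By (C1) and (C2), applied to $L$ alone, $t^c\theta_*f$ is a unit multiple of $t^{c+e+a}\iota$, with $c$ independent of $j$. The claim gives
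$$\dim\Ext^1(Z,Y)\ge w(n-e-c-c_1).$$
On the other hand, the long exact sequence of $t^nL\to L'\to Z$ and \eqref{adj} give
$$\dim\Ext^1(Z,Y)\le\vol(t^nL)-\vol(L')+c_2=w(n-\rho_pj)+c_2.$$
Here $c_2$ is the total length of the torsion in $\Ext^1$ and $\Ext^2$ of $(L,Y_O)$ and $(L',Y_O)$. It does not depend on $j$, because $\tau Y\cong Y$. This proves the inequality for $e$.

For $e'$ we apply the dual argument to the images of $\Hom(Y_O,L)$ in $\Hom(Y_K,M)$. The image for $\tau L$ is the dual lattice of $\Gamma_L$, so the same number $\rho_p$ appears.
\end{proof}

In the next two propositions we keep the hypothesis of Lemma \ref{rotation} and write $\rho=\rho_p$.

\begin{proposition}\label{nonneg}
We have $\rho\ge0$.
\end{proposition}

\begin{proof}
Suppose that $\rho<0$, and put $L_i=\tau^iL$ for a marked lattice $L$. Lemma \ref{order}(iii) gives $e(L_i,L_{i+1})=1$. For $j>0$ and large $q$ we have
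$$q\,e(L_{i+j},L_i)\ge e(L_{qj},L_0)>0$$
by Lemma \ref{rotation}. So, for distinct $i,j\in\{0,1,2\}$, we have $e(L_i,L_j)\ge1$ unless $(i,j)=(0,2)$. The same holds for $e'$.

After adding projective lattices, we may regard $L_0,L_1,L_2$ as lattices in one $A\otimes K$-module $\widetilde M$, compatibly with the markings. Inside $\widetilde M\otimes k^{14m}$ put
$$\Lambda=L_0^{4m}\oplus L_1^{6m}\oplus L_2^{4m},\qquad\Lambda'=L_0^{7m}\oplus L_1^{7m}.$$
Fix a large $n$, independent of $m$. The modules $N_X=\Lambda/t^nX\Lambda'$, for $X\in\GL_{14m}(k)$, form an algebraic family of dimension $196m^2$. The dimension $d$ of each $N_X$ is proportional to $m$.

Let $\theta\colon N_X\to N_{X_1}$ be an isomorphism. By Lemma \ref{order}(i), applied to $\theta$ and $\theta^{-1}$, the matrix $\chi'(\theta)$ is integral, and its reduction modulo $t$ lies in $G'=\GL_{7m}\times\GL_{7m}$. By \eqref{topbottom}, $\chi(\theta)$ is then integral and invertible. By Lemma \ref{order}(i) again, its reduction lies in the group $G$ of block matrices of sizes $4m,6m,4m$ whose only off-diagonal block goes from $L_0$ to $L_2$. Thus $X_1\in GXG'$. Since
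$$\dim G+\dim G'=84m^2+98m^2=182m^2,$$
every isomorphism class has codimension at least $14m^2$ in the family.

But $A$ is tame, so its modules of dimension $d$ are covered by finitely many families with at most $d$ parameters. Hence some isomorphism class has codimension at most $d$. For large $m$ this is a contradiction.
\end{proof}

\begin{proposition}\label{weights}
We have $\rho=1/r_p$, where $1/\infty=0$.
\end{proposition}

\begin{proof}
Suppose first that a tube of rank $r$ is attached to $(\cM,p)$, and mark its chain by a common isomorphism. Lemma \ref{chain}(ii) gives $e(\Lambda_a,\Lambda_{a+1})=1$. So $e(\Lambda_{a+1},\tau\Lambda_a)=0$ by Lemma \ref{order}(iii).

For large $b$, choose an isomorphism $\theta\colon X_{a+1,b+1}\to\tau X_{a,b}$. By Lemma \ref{order}(i), $\chi(\theta)$ is integral. So $\chi(\theta^{-1})$ has valuation at most $0$, and $e(\tau\Lambda_a,\Lambda_{a+1})\le0$. It follows that $e(\Lambda_0,\tau^{jr}\Lambda_0)=j$ for all $j\in\mathbb Z$. Thus $\rho=1/r$ by Lemma \ref{rotation}.

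By Proposition \ref{nonneg}, it remains to find a tube when $\rho>0$. Fix a marked lattice $L$, and write $L'\le L''$ if $e(L',L'')\le0$. There is a least $r\ge1$ with $\tau^rL\le tL$. For otherwise Lemma \ref{order}(iii) would give $tL\le\tau^jL$ for all $j\ge2$, against Lemma \ref{rotation}. As $\tau^{r-1}L\not\le tL$, we also have $tL\le\tau^rL$. Hence $\rho=1/r$. The same argument applies to $e'$, and it therefore gives the same $r$.

Put $L_{qr+i}=t^q\tau^iL$ for $0\le i<r$. Both $e$ and $e'$ vanish in both directions between $\tau L_a$ and $L_{a+1}$. We work with the $L_a$ and their translates under $\tau^{\pm1}$, which form finitely many isomorphism classes.

Let $Y$ be indecomposable. Suppose that there is a map $h\colon L''\to L'$ of character $1$ which is divisible by a fixed high power of $t$. Write $L'\leadsto L''$ if $h^*\colon\fa_{L'}(Y)\to\fa_{L''}(Y)$ is non-zero. By (C1), this does not depend on $h$.

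The relation persists if $L'$ is replaced by a lattice $L^\circ$ which is $e$-equivalent to it. Indeed, an element of $\fa_{L'}(Y)$ is $\theta_*\iota$ for some $\theta\colon N_n(L')\to Y$. By (C1), an element of $\fa_{L^\circ}(N_n(L'))$ of character $1$ has the same restriction to $L''$ as $\iota$. By the pairing, the relation also means that $\fb_{\tau L''}(Y)\to\fb_{\tau L'}(Y)$ is non-zero. So, dually, $L''$ may be replaced by any $e'$-equivalent lattice.

Call $Y$ \emph{long} if $L_a\leadsto L_b$ for some $a,b$ with $b-a$ above a large constant, and let $\ell(Y)$ be the maximum of $b-a$. Then $\ell(\tau Y)=\ell(Y)$, and $\ell(Y)/r$ differs from the exponent of $\fa_L(Y)$ by a bounded amount.

\smallskip
\emph{The dimension of a long module $Y$ is bounded in terms of $\ell(Y)$.} Choose $a,b$ attaining the maximum, and maps $h\colon L_b\to L_a$ and $u\colon\tau L_b\to L_a$ of character $1$ as above. Choose $f\in\fa_{L_a}(Y)$ and $g\in\fb_{\tau L_b}(Y)$ with $\langle h^*f,g\rangle\ne0$.

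By maximality, neither $L_a\leadsto\tau L_b$ nor $\tau^{-1}L_a\leadsto L_b$ holds. So $u^*f=0$ and, by the pairing, $u_*g=0$. By (U) there are maps $\theta\colon N(u)\to Y$ and $\theta'\colon Y\to N(u)$ with
$$\langle(\theta'\theta)_*h^*\iota,\kappa\rangle\neq0.$$
The element $h^*\iota$ lies in the cyclic module $t^c\fa_{L_b}(N(u))$, on which $\theta'\theta$ acts by a scalar. Since $\langle h^*\iota,\kappa\rangle=t^{-1}$ by (C3), this scalar is a unit. So $\theta\theta'$ is not nilpotent, and $Y$ is a summand of $N(u)$. We may choose $u$ to depend only on $b-a$ and on $a$ modulo $r$, which proves the bound. In particular, long modules are periodic.

\smallskip
Fix $c_3\geq c$ such that every indecomposable $W$ with $t^{c_3}\fa_L(W)\ne0$ is long. By (C2) and (C3), $N_n(L)$ has exactly one indecomposable summand $Y_n$ with $t^c\fa_L(Y_n)\ne0$, and the exponent of $\fa_L(Y_n)$ tends to infinity with $n$. Fix $Y$ with $t^{c_3}\fa_L(Y)\neq0$.

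Suppose that $\fa_L$ has bounded exponent on the stable component of $Y$. By (U), for large $n$ there is a map $Y_n\to Y$ which is non-zero on $t^{c_3}\fa_L$, and $Y_n$ is not in that component. Using Auslander-Reiten triangles, we can write this map, for any $j$, as a sum of composites
$$Y_n\to W_j\to\dots\to W_1\to Y,$$
where the $W_i$ lie in the component and the last $j$ maps are radical. One of these composites is non-zero on $t^{c_3}\fa_L$. Its terms $W_i$ are long, so they have bounded dimension. This contradicts the Harada-Sai lemma.

So $\fa_L$ has unbounded exponent on the component. Being infinite and containing a periodic module, the component is a tube \cite{HPR80}. It is attached to $(\cM,p)$ by Proposition \ref{attached}.
\end{proof}

It remains to deal with the families to which Lemma \ref{rotation} does not apply. We use \cite[Theorem 1.3]{CCWX}: a tame algebra has a generator-cogenerator $G$ such that $\End_A(G)$ has global dimension at most $3$. Equivalently, every module $Z$ has an exact sequence $0\to G_1\to G_0\to Z\to0$, with $G_i\in\add G$, which remains exact under $\Hom_A(G,-)$. The argument below is modelled on the theory of general presentations \cite{DF15}.

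\begin{proposition}\label{finite}
Only finitely many families cross no periodic module.
\end{proposition}

\begin{proof}
Call these families exceptional. For each of them, spread out a sequence as above for the generic fibre. This gives sequences for almost all members, depending algebraically on $\lambda$, and a class $g(\cM)=[G_0]-[G_1]$ in the split Grothendieck group of $\add G$. We show that these classes are linearly independent.

Let $Z=\bigoplus Z_i$ be a sum of general members of exceptional families, where families may be repeated. The $Z_i$ are periodic, so all the modules $\Ext^j(\cM,Z_i\otimes k[x]_f)$ are torsion when $\cM$ is exceptional. By \eqref{torsion}, $\dim\Ext^1(Z_i,Z_j)$ is the multiplicity of $Z_i$ in $Z_j\oplus\Sigma Z_j$. This is zero for $i\ne j$. The space $\Ext^1(Z_i,Z_i)$ is spanned by the AR class and, if $\Sigma Z_i\cong Z_i$, by an isomorphism.

Consider the presentation of $Z$ as a point of $\Hom_A(G_1,G_0)$. The normal space to its orbit under $\Aut G_1\times\Aut G_0$ is the space of classes in $\Ext^1(Z,Z)$ which vanish on $G_0\to Z$. An isomorphism $Z_i\to\Sigma Z_i$ does not have this property, since a general member is not a summand of $\Sigma G$. So the normal space is spanned by the AR classes, which are the derivatives with respect to the parameters of the $Z_i$. Hence, as these parameters vary, the orbits fill a dense constructible subset of $\Hom_A(G_1,G_0)$. This remains true after adding an identity map to the presentation.

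Suppose that $\sum a_ig(\cM_i)=\sum b_jg(\cM'_j)$, with positive coefficients and disjoint sets of families. Both sides are non-empty, because the class determines the dimension. After adding identity maps we obtain two dense constructible subsets of the same space, and they meet. So a sum of general members of the $\cM_i$ is isomorphic to a sum of general members of the $\cM'_j$. This is impossible, as distinct families share only finitely many members.
\end{proof}

\begin{proof}[Proof of part (a) of the Theorem]
If $\cM$ crosses a periodic module, Lemma \ref{rotation} and Proposition \ref{weights} give $\sum(1-1/r_p)=2$. The solutions of this equation are the six types listed. By Proposition \ref{finite}, only finitely many families are left out.

Every family crosses a simple module, since its generic fibre is not projective. If the simple modules are $\Omega$-periodic, they are periodic, because $\nu$ permutes them. In that case no family is left out.
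\end{proof}

Finally, we suppose that $\cM$ has no puncture. Choose a chain at each point of $\PP^1$. At the points $\lambda$ with $f(\lambda)\ne0$, which we call \emph{ordinary}, take the chain $(x-\lambda)^a\cM$. After adding projective summands, all these chains lie in the completions of one $A\otimes k(x)$-module. They define a parabolic bundle on $\PP^1$, that is, a vector bundle $\mathcal B$ on $\XX$, with an action of $A$. Put
$$F(Z)=R\Gamma(\XX,\mathcal B\otimes Z)\in\cT,\qquad RY=\mathcal Hom_A(P_\bullet\otimes_A\mathcal B,\,Y\otimes\omega_\XX)[1].$$
Serre duality gives $\Hom(FZ,Y)=\Hom(Z,RY)$. Since $\coh\XX$ is hereditary, for each coherent sheaf $Z$ there is a natural exact sequence
\begin{equation}\label{uct}
0\to\Ext^1(Z,R^{-1}Y)\to\Hom(FZ,Y)\to\Hom(Z,R^0Y)\to0.
\end{equation}

The functor $F$ sends the indecomposable torsion sheaves $T$ to the modules $X_{a,b}$ of the attached tubes, and it preserves their Auslander-Reiten triangles. These modules are pairwise non-isomorphic by Proposition \ref{attached}. By adjunction, the multiplicity of $T$ in $R^0Y$ equals the multiplicity of $FT$ in $Y$. So, for indecomposable $Y$, the sheaf $R^0Y$ is a vector bundle unless $Y\cong FT$, and the unit identifies $T$ with the torsion of $R^0FT$.

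For a vector bundle $V$ and a reduced divisor $D$ of ordinary points, let $\delta_D\colon F(V(D)/V)\to\Sigma FV$ be the connecting map. Its source is a sum of members $M_\lambda=Fk(\lambda)$ with $\lambda\in D$.

\begin{lemma}\label{ghost}
Let $W$ be indecomposable and $z\colon W\to\Sigma FV$. Suppose that $Fq\circ z=0$ for all $q\colon V\to k(\mu)$, where $\mu$ runs through an infinite set of ordinary points. Then $z=F\gamma+z'$, where $z'$ factors through $\delta_D$ for every $D$ of large degree. Here $\gamma\in\Ext^1(T,V)$ if $W=FT$ with $T$ torsion, and $\gamma=0$ if $W$ is not of this form.
\end{lemma}

\begin{proof}
Regard $z$ as a linear form on $\Hom(FV,\tau W)$. Choose a reduced divisor $D'$ in the given set with $\Ext^1(V(-D'),R^{-1}\tau W)=0$. Every class in $\Ext^1(V,R^{-1}\tau W)$ then factors through $V\to V/V(-D')$. By hypothesis, $z$ vanishes on these classes. By \eqref{uct}, $z$ is a form on $\Hom(V,R^0\tau W)$.

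If $W=FT$, the torsion of $R^0\tau W$ is $\tau T$. The maps $F\gamma$ also satisfy the hypothesis, at the points outside the support of $T$. Since $F$ preserves the AR class of $T$, they induce all the forms on $\Hom(V,\tau T)$. So in either case we can choose $\gamma$ such that $z'=z-F\gamma$ vanishes on the maps from $V$ to the torsion of $R^0\tau W$.

For $D$ of large degree, every map $V(D)\to R^0\tau W$ lands in the torsion. So $z'$ vanishes on the image of $\Hom(FV(D),\tau W)$. This says that $z'$ becomes zero in $\Sigma FV(D)$, that is, it factors through $\delta_D$.
\end{proof}

\begin{proposition}\label{dense}
Let $Y$ be indecomposable. Suppose that all the $R^iY$ are vector bundles and that $\cH=R^0Y$ is non-zero. Then $Y\cong FV$ for an indecomposable subbundle $V$ of $\cH$.
\end{proposition}

\begin{proof}
At an ordinary point, the fibre of $\cH$ is $\Ext^1(k(\lambda),\cH)=\Ext^1(M_\lambda,Y)$. Let $V$ be the subbundle with generic fibre $H_1$, which is non-zero by Lemma \ref{layers}. By \eqref{uct}, the inclusion lifts to a map $j\colon FV\to Y$. Complete it to a triangle
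$$FV\xrightarrow{j}Y\xrightarrow{i}C\xrightarrow{\varepsilon}\Sigma FV.$$
We show that $C=0$. It then follows that $V$ is indecomposable, since $j$ is non-zero on the image of each summand of $V$.

By generic base change there is a cofinite set $U$ of ordinary points with the following property. For $\lambda\in U$, the fibre $V_\lambda$ consists exactly of the classes $\xi\in\Ext^1(M_\lambda,Y)$ which kill $\Hom(M_\mu,M_\lambda)$ for almost all $\mu$. We remove from $U$ the supports of the torsion sheaves $T$ for which $FT$ is a summand of $C$.

For $\xi\in V_\lambda$, the induced map $R^{-1}M_\lambda\to\cH$ vanishes on almost all fibres, so it is zero. By \eqref{uct} we obtain:
\begin{enumerate}
\item[($*$)] A class in $V_\lambda$ kills every radical map $M_\lambda\to M_\lambda$, and every map $FT\to M_\lambda$ with $T$ torsion and not supported at $\lambda$.
\end{enumerate}
The components of $j\delta_D$, for $D\subset U$, are classes of this kind. This has the following consequence.
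\begin{enumerate}
\item[($**$)] If $z$ is as in Lemma \ref{ghost} and $jz=0$, then $z$ factors through $\delta_D$ for all $D\subset U$ of large degree.
\end{enumerate}
Indeed, only the case $W=FT$ needs proof. Taking $D$ away from the support of $T$, we get $jz'=0$ by ($*$), and so $j\circ F\gamma=0$. Since $\cH/V$ is torsion-free, $\Ext^1(T,V)\to\Ext^1(T,\cH)$ is injective. Thus $\gamma=0$.

\smallskip
\emph{Step 1: $\varepsilon$ factors through $\delta_D$ for some $D\subset U$.} For $\lambda\in U$ put
$$E_\lambda=\{Fq\circ\varepsilon\mid q\colon V\to k(\lambda)\},\qquad E'_\lambda=\sum_{\mu\in U\setminus\{\lambda\}}\Hom(M_\mu,M_\lambda)\circ E_\mu.$$
These are subspaces of $\Ext^1(C,M_\lambda)$, which is dual to $\Hom(M_\lambda,C)$.

Suppose that $E_\lambda\not\subset E'_\lambda$ for some $\lambda$. Choose $y\colon M_\lambda\to C$ orthogonal to $E'_\lambda$ but not to $E_\lambda$. For $\mu\neq\lambda$, the space $E_\mu\circ y$ is orthogonal to $\Hom(M_\mu,M_\lambda)$, so it is zero. By ($**$), $\varepsilon y$ factors through $\delta_D$ with $\lambda\notin D$. Then $Fq\circ\varepsilon y=0$ for all $q\colon V\to k(\lambda)$, contrary to the choice of $y$.

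So $E_\lambda\subset E'_\lambda$ for all $\lambda\in U$, and the Harada-Sai lemma gives $E_\lambda=0$. Now apply ($**$) to the indecomposable summands of $C$.

\smallskip
\emph{Step 2: $C=0$.} With $D$ as in Step 1, put $V'=V(D)$, $T=V'/V$ and $\xi=j\delta_D$. Form a triangle
$$Y\xrightarrow{\alpha}E\xrightarrow{\pi}FT\xrightarrow{\xi}\Sigma Y.$$
By Step 1 and the octahedral axiom, $E=FV'\oplus C$. The restriction of $\pi$ to $FV'$ is induced by $V'\to T$, the $C$-component of $\alpha$ is $i$, and $\alpha j$ is induced by $V\subset V'$.

Suppose that $C$ has an indecomposable summand $C_1$. Let $\delta\colon\tau^{-1}E\to\Sigma E$ be the AR class of $C_1$, extended by zero. The map $Y\to C_1$ is not an isomorphism, because $j\ne0$. So $\delta\circ\tau^{-1}\alpha=0$, and $\delta=\theta\circ\tau^{-1}\pi$ for some $\theta\colon\tau^{-1}FT\to\Sigma E$. We identify $\tau^{-1}FT$ with $FT$. By ($*$), $\tau^{-1}\xi$ kills all radical maps $M_\mu\to FT$ with $\mu\in U$.

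Since $C_1$ is not a summand of $FT$, we have $\pi\delta=0$. So $\pi\theta$ factors through $\tau^{-1}\xi$, and it kills the same radical maps. By duality, $\pi\theta$ is a matrix of AR classes, so it lies in $F\Ext^1(T,T)$. As $\Ext^1(T,V')\to\Ext^1(T,T)$ is surjective, we can write
$$\theta=F\gamma'+\alpha\eta,\qquad\gamma'\in\Ext^1(T,V'),\quad\eta\in\Ext^1(FT,Y).$$

Let $\mu\in U\setminus D$ and $g\colon M_\mu\to FT$. We claim that $\eta g=0$. First, $g$ factors through $\tau^{-1}\pi$. Since $M_\mu\not\cong\tau^{-1}C_1$, this gives $\theta g=0$.

Next, $z=F\gamma'\circ g$ is killed by $Fq$ for every $q\colon V'\to k(\lambda)$ with $\lambda\notin D$. Apply Lemma \ref{ghost} to $V'$, with a divisor $D'\subset U$ disjoint from $D\cup\{\mu\}$. The maps $q$ at $\mu$ show that $\gamma=0$. So $z$ factors through the connecting map of $V'\subset V'(D')$, which is induced by that of $V\subset V(D')$. By ($*$), $z$ becomes zero in $\Sigma E$.

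Thus $\alpha\eta g=0$, so $\eta g=\xi g'$ for some $g'\colon M_\mu\to FT$. This is zero by ($*$), as claimed.

By the choice of $U$, the components of $\eta$ lie in the fibres of $V$. So $\eta$ factors through $j$, and $i\eta=0$. Hence $\theta$ has zero component in $\Sigma C$, and so does $\delta$. This contradiction proves that $C=0$.
\end{proof}

\begin{proof}[Proof of part (b) of the Theorem]
Let $Y$ be indecomposable with $RY\ne0$. If some $R^iY$ has torsion, then $Y$ is a shift of some $FT$. Otherwise Proposition \ref{dense} applies to a shift of $Y$. In both cases $Y$ is the image of an indecomposable object.

The condition $RY\ne0$ says that $\Ext^i(FT,Y)\ne0$ for some $i$ and some torsion sheaf $T$, so it is invariant under $\tau$. If $RY\ne0$ and $RW=0$, adjunction gives $\Ext^*(Y,W)=0$, and duality gives $\Ext^*(W,Y)=0$. Since $A$ is connected and $R\neq0$, it follows that $R$ is non-zero on every simple module. An object $W$ with $RW=0$ is then orthogonal to all simple modules, so it is zero. This proves the first assertion.

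We now count families. If $T$ is a simple sheaf with $\tau T\cong T$, then $\Sigma^{-2}FT\cong\nu^{-1}FT$. So the modules $\Sigma^iFT$, for all such $T$ and all $i$, have bounded dimension. This has two consequences. Only finitely many families have a member which is a shift of the image of a torsion sheaf. Also, for some $m\ge1$, the module $\Sigma^mM_\lambda$ is a member of $\cM$ for almost all $\lambda$.

Suppose that $\cM$ crosses no periodic module. Then every member $Y$ of every family has $R^iY$ torsion for all $i$, so it is a shift of some $FT$. Hence there are only finitely many families.

Otherwise $\sum(1-1/r_p)=2$, so $\XX$ is tubular. Let $Y$ be a member of one of the remaining families, of dimension at most $d$. The $R^iY$ are vector bundles, and whether $R^iY$ vanishes depends only on $i$ modulo $m$. So $\Sigma^iY\cong FV$, with $V$ an indecomposable bundle and $0\le i<m$.

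The functor $F$ is faithful on vector bundles. Indeed, a non-zero map $V_1\to V_2$ gives, at a general point, a non-zero composite $k(\lambda)[-1]\to V_1\to V_2\to k(\lambda)$, whose image is an AR class. So, for the line bundles $V_j$ in a tilting object of $\coh\XX$, the dimensions of $\Hom(V_j,V)$ and of $\Ext^1(V_j,V)=D\Hom(V,\tau V_j)$ are bounded by a constant multiple of $d$. Hence the class of $V$ in $K_0(\XX)$ takes polynomially many values.

Up to finitely many, the indecomposable bundles of a given class on a tubular weighted projective line form a single algebraic family over a curve \cite{LM93,Ri84}. By Chevalley's theorem, each class and each $i$ can account for infinitely many members of at most one family of $A$. So the number of families of rank at most $d$ is bounded by a polynomial in $d$.
\end{proof}

\begin{proof}[Proof of part (c) of the Theorem]
By (b), every family has a puncture. By (a), all but finitely many families then have type $(\infty,\infty)$ or $(2,2,\infty)$. Each of the others has only finitely many points which are not ordinary. The statement on tubes follows from Proposition \ref{attached}.
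\end{proof}

\begin{proof}[Proof of the Corollary]
(i) The simple modules are periodic. So, by induction on the length of $Y$, the socles of the modules $\tau^jY$ have bounded dimension. Hence every module is periodic, and the stable components are tubes \cite{HPR80}. By the Theorem every family has type $(\infty,\infty)$ or $(2,2,\infty)$, so the tubes have rank $1$ or $2$.

If $A$ is symmetric, then $\tau=\Omega^2$, and the periods divide $4$. Suppose that the simple top of an indecomposable projective $P$ has period $1$ or $2$. Then $\operatorname{rad}P\cong P/\operatorname{soc}P$, so the only arrow starting or ending at that vertex is a loop. Then $A$ is local and uniserial, which is excluded.

(ii) The category $\cT$ is $3$-Calabi-Yau \cite[Theorem 3.3]{KR07}, so $\tau\cong\Omega^{-2}$. Together with $\tau=\Omega^2\nu$, this gives $\Omega^{-4}\cong\nu\cong\tau^2$. So the simple modules are $\Omega$-periodic, and by (i) they are fixed by $\nu$. Thus $A$ is weakly symmetric.

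The functor $\Hom_\cC(T,-)$ induces an equivalence $\cC/(\Sigma T)\simeq\operatorname{mod}A$. Under it, $\Sigma^2$ induces $\nu$ on $\add T$, and $\Sigma$ induces $\tau$ on the indecomposable objects outside $\add(T\oplus\Sigma T)$ \cite[Sections 2.1 and 3.5]{KR07}. So $\Sigma^2$ fixes every object.
\end{proof}

\begin{rem}
\begin{itemize}
\item[(1)] The exceptions in the Theorem cannot be avoided. Brauer graph algebras of non-polynomial growth have tubes given by Green walks, and these can have arbitrarily large rank \cite{Duf18}. The proof shows that a family can violate the equation in (a) only if it crosses no periodic module. We do not determine the types of these finitely many families.

\item[(2)] The result of \cite{CCWX} is used only in Proposition \ref{finite}. Part (b), the Corollary, and the equation in (a) for every family which crosses a periodic module do not depend on it.

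\item[(3)] The question in \cite{ES18} also asks for an isomorphism of bimodules $\Omega^4_{A^e}(A)\cong A$. We do not prove this. The Corollary shows that the algebras in that question are of generalized quaternion type in the sense of \cite{ES19}.
\end{itemize}
\end{rem}

\begin{thebibliography}{99}

\bibitem{BES15} J.~Bia{\l}kowski, K.~Erdmann, A.~Skowro\'nski, Periodicity of self-injective algebras of polynomial growth, J. Algebra 443 (2015) 200--269.

\bibitem{BR87} M.~C.~R. Butler, C.~M. Ringel, Auslander-Reiten sequences with few middle terms and applications to string algebras, Comm. Algebra 15 (1987) 145--179.

\bibitem{CCWX} L.~Chen, Z.~Chen, Y.~Wen, W.~Xia, Auslander-Reiten translation and the representation dimension of tame algebras, arXiv:2611.41684.

\bibitem{CB88} W.~Crawley-Boevey, On tame algebras and bocses, Proc. London Math. Soc. (3) 56 (1988) 451--483.

\bibitem{CB89} W.~Crawley-Boevey, Functorial filtrations II: clans and the Gelfand problem, J. London Math. Soc. (2) 40 (1989) 9--30.

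\bibitem{CB91} W.~Crawley-Boevey, Tame algebras and generic modules, Proc. London Math. Soc. (3) 63 (1991) 241--265.

\bibitem{DF15} H.~Derksen, J.~Fei, General presentations of algebras, Adv. Math. 278 (2015) 210--237.

\bibitem{DG01} Yu.~A. Drozd, G.-M. Greuel, Tame and wild projective curves and classification of vector bundles, J. Algebra 246 (2001) 1--54.

\bibitem{Duf18} D.~Duffield, Auslander-Reiten components of symmetric special biserial algebras, J. Algebra 508 (2018) 475--511.

\bibitem{EHS23} K.~Erdmann, A.~Hajduk, A.~Skowyrski, Tame symmetric algebras of period four, arXiv:2304.08414.

\bibitem{ES08} K.~Erdmann, A.~Skowro\'nski, Periodic algebras, in: Trends in representation theory of algebras and related topics, Eur. Math. Soc., Z\"urich, 2008, pp. 201--251.

\bibitem{ES18} K.~Erdmann, A.~Skowro\'nski, Weighted surface algebras, J. Algebra 505 (2018) 490--558.

\bibitem{ES19} K.~Erdmann, A.~Skowro\'nski, Algebras of generalized quaternion type, Adv. Math. 349 (2019) 1036--1116.

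\bibitem{GL87} W.~Geigle, H.~Lenzing, A class of weighted projective curves arising in representation theory of finite dimensional algebras, in: Lecture Notes in Math. 1273, Springer, 1987, pp. 265--297.

\bibitem{HPR80} D.~Happel, U.~Preiser, C.~M. Ringel, Vinberg's characterization of Dynkin diagrams using subadditive functions with application to DTr-periodic modules, in: Lecture Notes in Math. 832, Springer, 1980, pp. 280--294.

\bibitem{KR07} B.~Keller, I.~Reiten, Cluster-tilted algebras are Gorenstein and stably Calabi-Yau, Adv. Math. 211 (2007) 123--151.

\bibitem{Kr98} H.~Krause, Generic modules over Artin algebras, Proc. London Math. Soc. (3) 76 (1998) 276--306.

\bibitem{Lad16} S.~Ladkani, From groups to clusters, arXiv:1608.00321.

\bibitem{LM93} H.~Lenzing, H.~Meltzer, Sheaves on a weighted projective line of genus one, and representations of a tubular algebra, in: CMS Conf. Proc. 14, Amer. Math. Soc., 1993, pp. 313--337.

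\bibitem{Ri84} C.~M. Ringel, Tame algebras and integral quadratic forms, Lecture Notes in Math. 1099, Springer, 1984.

\bibitem{Sk06} A.~Skowro\'nski, Selfinjective algebras: finite and tame type, in: Contemp. Math. 406, Amer. Math. Soc., 2006, pp. 169--238.

\bibitem{VD} Y.~Valdivieso-D\'iaz, Jacobian algebras with periodic module category and exponential growth, J. Algebra 449 (2016) 163--174; arXiv:1309.2708.

\end{thebibliography}

\end{document}
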